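\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\diag}{diag}

\title{Negative curvature under branching and drilling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a ramified cover of any closed negatively curved Riemannian
manifold, branched along totally geodesic submanifolds of codimension two
which are disjoint or cross orthogonally, carries a smooth metric of
negative curvature. Nothing is assumed about symmetry, pinching, normal
bundles or tube radii. We also show that the complement of a closed
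totally geodesic submanifold of codimension two carries a complete finite
volume metric with curvature bounded above by a negative constant.
\end{abstract}

\section{Introduction}

Gromov and Thurston proved that a cyclic cover of a closed hyperbolic
manifold, ramified along a totally geodesic submanifold of codimension
two, has a smooth metric of negative curvature \cite{GT}. If the base $M$
only has curvature $\leq -1$, the lifted singular metric is still locally
CAT($-1$) \cite[4.4]{G1}, and the branches may be allowed to cross
orthogonally; see \cite{CD,Al}. One would like to know whether the cover
always has a \emph{smooth} negatively curved metric. The corresponding
statement for nonpositive curvature is false: Stadler \cite{St}, solving
an exercise of Gromov, showed that it fails for covers of a product of two
surfaces ramified along the diagonal. There are positive results for
complex hyperbolic manifolds branched along divisors, due to Mostow and
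Siu \cite{MS} and to Zheng \cite{Zh} (see \cite{ST} for the existence of
such covers), and under additional hypotheses on the branch locus, due to
Fornari and Schroeder \cite{FS}. As far as we know, the general case has
remained open. In theorem \ref{cover} we settle it affirmatively. The
metric is changed only in an arbitrarily small neighborhood of the branch
locus, and the upper curvature bound rises by an arbitrarily small amount.

The limiting case of branching is drilling. Kerckhoff put a negatively
curved metric on the complement of a simple closed geodesic in a
hyperbolic 3--manifold \cite{Ko}, and Agol \cite{Ag} gave an explicit
version with curvature at most $-\tanh^2R$, where $R$ is the tube radius.
In higher dimensions, complete negatively curved metrics of finite volume
were found by Fujiwara \cite{Fu} and by Abresch and Schroeder \cite{AS} for
real hyperbolic manifolds, by Belegradek \cite{Be} for complex hyperplane
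complements, and by Minemyer \cite{Mi} for totally real surfaces in complex
hyperbolic surfaces. These constructions use the explicit form of the
locally symmetric metric. In theorem \ref{drill} we treat every closed
manifold of curvature $\leq-1$, with a curvature bound arbitrarily close
to $-\tanh^2R$.

Like the constructions of Gromov--Thurston and Kerckhoff, ours lengthens a
tube in the radial direction. In variable curvature the tube is not a
warped product, so we realize the lengthened tube as a graph in
$M\times\RR^k$ and estimate its curvature by the Gauss equation. The
positive curvature which appears turns out to be bounded independently of
the width of the tube, and a conformal change removes it. As a corollary,
a cover ramified along submanifolds with normal crossings has a smooth
negatively curved metric as soon as its singular metric is nonpositively
curved.

\section{Constructions}

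An \emph{orthogonal arrangement} in a Riemannian manifold $M$ is a union
$\Sigma=\Sigma_1\cup\dots\cup\Sigma_k$ of closed embedded totally geodesic
submanifolds of codimension two, not necessarily connected, such that the
normal planes of $\Sigma_i$ and $\Sigma_j$ are orthogonal at each point of
$\Sigma_i\cap\Sigma_j$, $i\ne j$. A \emph{cover ramified along $\Sigma$} is
a map $\pi\colon N\to M$ of closed manifolds which near each point of $N$
is topologically equivalent to
$$(\zeta_1,\dots,\zeta_l,x)\mapsto(\zeta_1^{m_1},\dots,\zeta_l^{m_l},x)
\in\CC^l\times\RR^{n-2l},$$
where the branches of $\Sigma$ correspond to the vanishing of the complex
coordinates. The \emph{local degree} $m_i\geq1$ is a locally constant
function on $\pi^{-1}(\Sigma_i)$.

\begin{theorem}\label{cover}
Let $(M,g)$ be a closed Riemannian manifold with sectional curvature
$\leq-1$, and let $\pi\colon N\to M$ be a cover ramified along an orthogonal
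arrangement $\Sigma$. For each $\epsilon>0$ and each neighborhood $U$ of
$\Sigma$, there is a smooth Riemannian metric on $N$ which has sectional
curvature $\leq-1+\epsilon$ and equals $\pi^*g$ outside $\pi^{-1}(U)$.
\end{theorem}

\begin{theorem}\label{drill}
Let $(M,g)$ be a closed Riemannian manifold with sectional curvature
$\leq-1$, and let $\Sigma$ be a closed totally geodesic submanifold of
codimension two with an embedded open tube of radius $R$. For
$0<c<\tanh R$ and $\epsilon>0$, there is a complete smooth metric on
$M\setminus\Sigma$ which equals $g$ outside the tube, has sectional
curvature $\leq-c^2$, and has volume less than $\Vol(M,g)+\epsilon$.
\end{theorem}

\noindent{\bf Remark}\quad Both theorems remain true if ``sectional
curvature'' is replaced by ``curvature operator'' in hypothesis and
conclusion. The proofs are the same, with the inequalities below read on
all bivectors rather than on decomposable ones.

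\medskip
Let $r_i$ be the distance to $\Sigma_i$. Both metrics will have the form
$$\hat g=y^{-2}h,\qquad h=g+\sum_i p_i(r_i)^2\,dr_i^2 .$$
The value $p_i(0)=\sqrt{m_i^2-1}$ brings the cone angle $2\pi m_i$ down to
$2\pi$, while a non-integrable $p_i$ sends $\Sigma_i$ to infinity. The
function $y$ will be strongly concave in the directions normal to
$\Sigma_i$ wherever $p_i\neq0$. To get a metric on $N$ which is smooth
across the branch locus, we will first have to make $g$ rotationally
symmetric near each branch.

For symmetric bilinear forms $A,B$, let $A\wedge B$ be the multiple of the
Kulkarni--Nomizu product normalized so that, as a quadratic form on
bivectors,
$$(A\wedge B)(X\wedge Y)=\tfrac12\big(A(X,X)B(Y,Y)+A(Y,Y)B(X,X)\big)-A(X,Y)B(X,Y).$$
For 1--forms we have
$\alpha^2\wedge\beta^2=\frac12(\alpha\wedge\beta)^2$. Hence
$A\wedge B\geq0$ when $A,B\geq0$, and it follows that
\begin{equation}\label{mono}
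\pm A\leq A'\ \text{ and }\ \pm B\leq B'\quad\text{imply}\quad
\pm A\wedge B\leq A'\wedge B'.
\end{equation}
We regard the curvature tensor as a quadratic form $\Rm_g$ on bivectors,
so that $g$ has curvature $\leq-\kappa$ exactly when
$\Rm_g\leq-\kappa\, g\wedge g$ on decomposable bivectors. The formula for a
conformal change $\hat g=y^{-2}h$ reads
\begin{equation}\label{conformal}
y^4\Rm_{\hat g}=y^2\Rm_h+2y\,h\wedge\Hess_hy-|dy|_h^2\,h\wedge h .
\end{equation}
Since $y^4\hat g\wedge\hat g=h\wedge h$, we obtain the sectional curvature
$\hat K$ of $\hat g$ by dividing this by $h\wedge h$.

Gradients and Hessians without a subscript refer to $g$. Put
$$H_i=\Hess r_i,\qquad P_i=\Hess(r_i^2/2)=dr_i^2+r_iH_i .$$

\begin{lemma}\label{distance}
Let $\Sigma$ be an orthogonal arrangement in a closed negatively curved
manifold $(M,g)$. There are $\delta,C>0$ such that each tube
$\{r_i<\delta\}$ is embedded, and in this tube the following hold, for
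$j\neq i$.
\begin{enumerate}
\item $\Sigma_j$ is a union of normal disks of $\Sigma_i$. In particular
$\nabla r_i$ is tangent to $\Sigma_j$.
\item $H_i\geq0$, $\ 0\leq P_i\leq Cg$, and $H_i\wedge H_i\leq C\,P_i\wedge g$.
\item $|\langle\nabla r_i,\nabla r_j\rangle|\leq Cr_ir_j$ wherever $r_j<\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The normal planes of $\Sigma_i$ along $\Sigma_i\cap\Sigma_j$ are tangent
to $\Sigma_j$, so their exponential images lie in $\Sigma_j$. These images
have dimension $n-2$, so they fill a neighborhood of $\Sigma_i\cap\Sigma_j$
in $\Sigma_j$. The rest of $\Sigma_j$ is at positive distance from
$\Sigma_i$.

(2) Along a geodesic normal to $\Sigma_i$, consider the Jacobi fields $J$ of
variations through unit speed normal geodesics. They span
$(\nabla r_i)^\perp$, and $H_i(J,J)=\langle J',J\rangle$. This quantity
vanishes at $r_i=0$ because $\Sigma_i$ is totally geodesic, and it is
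nondecreasing because the curvature is negative. As
$H_i(\nabla r_i,\cdot)=0$, we get $H_i\geq0$. The function $r_i^2$ is
smooth, so $P_i$ is bounded.

The fields with $J(0)\in T\Sigma_i$ and $J'(0)=0$ satisfy
$|J'|\leq Cr_i|J|$. Together with $\nabla r_i$ they span a hyperplane, so
all but one of the eigenvalues $\lambda_a$ of $H_i$ are at most $Cr_i$. Thus
$\lambda_a\lambda_b\leq Cr_i(\lambda_a+\lambda_b)$ for $a\ne b$. This says
that $H_i\wedge H_i\leq2C\,(r_iH_i)\wedge g\leq 2C\,P_i\wedge g$.

(3) The function $f=\langle\nabla(r_i^2/2),\nabla(r_j^2/2)\rangle$ is
smooth and vanishes on $\Sigma_j$. Along $\Sigma_j$ we also have
$df=P_j(\nabla(r_i^2/2),\cdot)=0$, by (1). So $f$ vanishes to second order
on $\Sigma_j$, and likewise on $\Sigma_i$. These submanifolds are
transverse, and Taylor's formula, applied in the two sets of normal
variables in turn, gives $|f|\leq Cr_i^2r_j^2$.
\end{proof}

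We come to the main estimate. It is a pointwise statement on
$M\setminus\Sigma$, and its sums run over those $i$ for which $r_i<\delta$.
Let $0<\rho<\delta$ and $\Lambda\geq1$. Let $p_i$ be smooth nonincreasing
functions on $(0,\infty)$ which vanish on $[\rho,\infty)$, put
$v_i=\sqrt{1+p_i^2}$, and assume that
\begin{equation}\label{profile}
r\,|p_i'(r)|\leq\Lambda\, v_i(r).
\end{equation}
This condition is unchanged by rescaling $r$. Functions of one variable
with subscript $i$ are evaluated at $r_i$. We set
$$P=\sum_{i\,:\,r_i\leq\rho}P_i .$$

\begin{lemma}\label{curvature}
Let $h=g+\sum p_i^2dr_i^2$ and $\hat g=y^{-2}h$, where $y\geq1$ and
$dy=-\sum a_iv_i\,dr_i$ for smooth functions $0\leq a_i\leq1$ of one
variable. If $\delta$ is small enough, depending only on $g$ and $\Sigma$,
then
$$y^4\Rm_{\hat g}\leq y^2\Rm_g-|dy|_h^2\,h\wedge h
+2y\,h\wedge\Big(C_0\,yP-\sum_i\Big(a_i'v_i\,dr_i^2+\frac{a_i}{v_i}H_i\Big)\Big),$$
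where $C_0$ depends only on $g$, $\Sigma$ and $\Lambda$.
\end{lemma}

\begin{proof}
Let $u_i$ and $s_i$ be functions of $r_i$ with $du_i=p_i\,dr_i$ and
$ds_i=v_i\,dr_i$. Then $h$ is the metric induced on the graph of $(u_i)$ in
the product of $M$ with a Euclidean space. The vectors $(-\nabla u_i,e_i)$
span the normal space of the graph, and their Gram matrix is
$G_{ij}=\delta_{ij}+\langle\nabla u_i,\nabla u_j\rangle$. The second
fundamental form has inner product $\Hess u_i$ with the $i$th of them.
Therefore
\begin{align}
\Rm_h&=\Rm_g+\sum_{i,j}G^{ij}\Hess u_i\wedge\Hess u_j,\label{gauss}\\
\Hess_hr_i&=H_i-\sum_{j,l}\langle\nabla r_i,\nabla u_j\rangle\,G^{jl}\Hess u_l.\label{hess}
\end{align}
Put $t_i=p_i/v_i\in[0,1)$ and
$$B_i=\frac{\Hess u_i}{v_i}=\frac{p_i'}{v_i}\,dr_i^2+t_iH_i .$$
Then $B_i=0$ where $r_i\geq\rho$. By \eqref{profile}, and because
$p_i'\leq0$ and $dr_i^2\wedge dr_i^2=0$, we have
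\begin{equation}\label{B}
\pm r_iB_i\leq\Lambda P_i,\qquad B_i\wedge B_i\leq H_i\wedge H_i .
\end{equation}

Call a matrix \emph{small} if its $(i,j)$ entry is $O(r_ir_j)$ for all
$i,j$, with a constant depending only on $g$ and $\Sigma$. By lemma
\ref{distance}, the Gram matrix of the $\nabla r_i$ is $I+\Gamma$ with
$\Gamma$ small. Let $V=\diag(v_i)$, $T=\diag(t_i)$ and $E=T\Gamma T$. Then
$G=V(I+E)V$. Once $\delta$ is small enough, the Neumann series shows that
$(I+E)^{-1}-I$ is small. So the sum in \eqref{gauss} is
$\sum(\delta_{ij}+O(r_ir_j))B_i\wedge B_j$. Now \eqref{mono}, \eqref{B} and
lemma \ref{distance}(2) give
\begin{equation}\label{first}
\Rm_h\leq\Rm_g+C\,P\wedge g\leq\Rm_g+C\,P\wedge h .
\end{equation}

The coefficient of $B_l$ in the sum in \eqref{hess} is the $(i,l)$ entry of
$(I+\Gamma)T(I+E)^{-1}$. Since $I-T^2=V^{-2}$, we have
$(I+\Gamma)T=T(I+E)+V^{-2}\Gamma T$, and so this matrix is
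$$T+V^{-2}\,\Gamma T(I+E)^{-1},$$
where $\Gamma T(I+E)^{-1}$ is small. Moreover
$H_i-t_iB_i=v_i^{-2}H_i-(v_i'/v_i)\,dr_i^2$. It follows that
$$\Hess_hs_i=v_i\Hess_hr_i+v_i'\,dr_i^2
=\frac1{v_i}\Big(H_i+\sum_lO(r_ir_l)B_l\Big)\geq\frac{H_i}{v_i}-CP .$$
As $dy=-\sum a_i\,ds_i$ with $0\leq a_i\leq1$, we obtain
\begin{equation}\label{second}
\Hess_hy\leq CP-\sum_i\Big(a_i'v_i\,dr_i^2+\frac{a_i}{v_i}H_i\Big).
\end{equation}
Substitute \eqref{first} and \eqref{second} in \eqref{conformal}, and use
$y\geq1$.
\end{proof}

The \emph{rotations about $\Sigma_i$} are the maps
$\exp_x(\xi)\mapsto\exp_x(e^{\sqrt{-1}\theta}\xi)$, where $\xi$ is a short
normal vector at $x\in\Sigma_i$. If the normal bundle is not orientable they
are defined only locally along $\Sigma_i$, up to the sign of $\theta$; this
makes no difference in what follows.

\begin{lemma}\label{symmetric}
In the situation of theorem \ref{cover}, for each $0<\kappa<1$ there is a
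metric on $M$ of curvature $\leq-\kappa$, equal to $g$ outside $U$, for
which $\Sigma$ is still an orthogonal arrangement and the rotations about
each $\Sigma_i$ are isometries near $\Sigma_i$.
\end{lemma}

We postpone the proof of this lemma until after the proofs of the two
theorems.

\begin{proof}[Proof of theorem \ref{cover}]
We may assume $\epsilon<1$. Replace $g$ by the metric of lemma
\ref{symmetric}, with $\kappa=1-\epsilon/2$. Choose $\delta$ as in lemma
\ref{curvature}, and so small that on each tube of radius $3\delta$ lemma
\ref{distance} holds and the rotations are isometries. We also require these
tubes to lie in $U$, and $m_i$ to extend to a locally constant function on
$\pi^{-1}\{r_i<\delta\}$. We pull $g$ and $r_i$ back to
$N\setminus\pi^{-1}(\Sigma)$ without changing notation. Let $m$ be the
largest local degree.

For each integer $1\leq d\leq m$, fix a smooth nonincreasing function $q_d$
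which equals $\sqrt{d^2-1}$ near $0$ and vanishes on $[1,\infty)$. Put
$p_i(r)=q_{m_i}(r/\rho)$. Then $1\leq v_i\leq m$, and \eqref{profile} holds
with $\Lambda$ independent of $\rho$. So $C_0$ is independent of $\rho$. Set
$$A=2m(C_0+m^2),\qquad\eta=\epsilon/(8k).$$
For small $\rho$ there is a smooth function $a$ with
$$a(r)=Ar\ \text{ for }r\leq\rho,\qquad a(r)=0\ \text{ for }r\geq\delta/2,
\qquad0\leq a\leq2A\rho,\qquad a'\geq-\eta .$$
Take $a_i=a$ and $y=1+\sum_i\int_{r_i}^{\delta}a\,v_i\,dr$. For small $\rho$
we have $a\leq1$ and $1\leq y\leq2$. The resulting metric $\hat g$ agrees
with $g$ outside the tubes.

We first bound its curvature. Since $h-g\leq m^2P$, we have
$$h\wedge h=g\wedge g+(h-g)\wedge(h+g)\leq g\wedge g+2m^2P\wedge h,$$
and so $\Rm_g\leq-\kappa\,h\wedge h+2m^2P\wedge h$. The form
$a'v_i\,dr_i^2+(a/v_i)H_i$ is at least $(A/m)P_i$ where $r_i\leq\rho$.
Elsewhere $v_i=1$, and this form is at least $-\eta h$. Lemma
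\ref{curvature} now gives
$$y^4\Rm_{\hat g}\leq(-\kappa y^2+2k\eta y)\,h\wedge h
+2y\big((C_0+m^2)y-A/m\big)\,P\wedge h .$$
The last term is nonpositive by the choice of $A$. Thus
$\hat K\leq-\kappa+4k\eta=-1+\epsilon$.

It remains to extend $\hat g$ smoothly over $\pi^{-1}(\Sigma)$; the
curvature bound will then hold there by continuity. Let $o\in M$ lie on
exactly the branches $\Sigma_1,\dots,\Sigma_l$, say. Near $o$, the rotations
about one of these branches are isometries which preserve every branch, by
lemma \ref{distance}(1). Hence they commute with the rotations about the
others, and they preserve every $r_j$ with $r_j(o)<\delta$. We obtain an
isometric action of the torus $T^l$, which in normal coordinates
$(z_1,\dots,z_l,x)\in\CC^l\times\RR^{n-2l}$ at $o$ is the standard one.

We use the following standard consequence of Whitney's theorem on even
functions \cite{Wh}. A smooth invariant function is a smooth function of
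$(|z_1|^2,\dots,|z_l|^2,x)$. More generally, a smooth function which
transforms by a character of $T^l$ is a smooth invariant function times the
monomial of least degree in the $z_i,\bar z_i$ with that character. In
particular $r_i^2/|z_i|^2$ is smooth, positive and invariant. After
multiplying $z_i$ by the square root of this function, we have equivariant
coordinates with $|z_i|=r_i$. Write $z_i=r_ie^{\sqrt{-1}\theta_i}$.

Applying the same fact to the coefficients of $g$ in the coframe
$dz_i,d\bar z_i,dx$, we find that
$$g=\sum_{i\leq l}b_i\,|dz_i|^2+Q .$$
Here the $b_i$ are smooth and invariant, and $Q$ is a quadratic expression
in $r_i\,dr_i$, $r_i^2\,d\theta_i$ and $dx$ with smooth invariant
coefficients. Because $|z_i|$ is the distance to $\Sigma_i$, we have $b_i=1$
on $\Sigma_i$, so $b_i-1$ is divisible by $r_i^2$. As
$r_i^2|dz_i|^2=(r_i\,dr_i)^2+(r_i^2\,d\theta_i)^2$, we may absorb
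$(b_i-1)|dz_i|^2$ into $Q$ and take $b_i=1$.

Near a point of $N$ over $o$, use the coordinates $(\zeta,x)$, where
$$\zeta_i=m_ir_i\,e^{\sqrt{-1}\,\theta_i/m_i}.$$
Smooth invariant functions are smooth in $(\zeta,x)$, and so are the forms
$r_i\,dr_i$ and $r_i^2\,d\theta_i$. On the overlap of two of our charts on
$M$, the coordinates $z_i$ for the branches common to both differ, up to
conjugation, by smooth invariant factors of modulus one, and the remaining
coordinates are invariant under the rotations about these branches. So the
charts $(\zeta,x)$ are smoothly compatible, and they define the smooth
structure of $N$. Close to our point,
$$|dz_i|^2+p_i^2\,dr_i^2=m_i^2\,dr_i^2+r_i^2\,d\theta_i^2=|d\zeta_i|^2
\qquad(i\leq l),$$
and the $i$th summand of $y$ is a constant minus $Am_ir_i^2/2$. The terms of
$h$ and $y$ with $j>l$ are built from the smooth invariant functions $r_j$.
Thus $h$ and $y$ are smooth. At $\zeta=0$, the form $h$ is the sum of
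$\sum|d\zeta_i|^2$ and a positive definite form in $dx$. Hence $\hat g$ is a
smooth Riemannian metric on $N$.
\end{proof}

\begin{proof}[Proof of theorem \ref{drill}]
Here $k=1$, and we drop the subscripts. Fix a smooth nonincreasing function
$q$ on $(0,\infty)$ which vanishes on $[1,\infty)$ and satisfies
$q(u)=1/(u\log(1/u))$ for small $u$. Put $p(r)=q(r/\rho)$, with $\rho\le1$.
Again \eqref{profile} holds with $\Lambda$ independent of $\rho$. We will
choose $0\leq a\leq1$, vanishing near $R$, and take
$y=1+\int_r^Rav\,dr$. Note that $|dy|_h=a$.

Where $r\geq\rho$ we have $h=g$ and $\Hess y=-a'dr^2-aH$. The Hessian
comparison theorem gives $H\geq\tanh r\,(g-dr^2)$ throughout the tube. So by
\eqref{conformal},
\begin{equation}\label{outer}
\hat K\leq-y^2-a^2+y\max\{-a'-a\tanh r,\ -2a\tanh r\}\qquad(r\geq\rho).
\end{equation}

Choose a smooth function $\tau$ on $[0,R]$ with $\tau=\tanh r$ near $R$,
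$\ 0\leq\tau'\leq\sech^2r$, and $\tau(0)>c$. Then $\tanh r\leq\tau\leq1$.
Define
$$y_0=\cosh r\,\Big(\sech R+\int_r^R\tau(u)\sech u\,du\Big),\qquad
a_0=-y_0'=\tau-y_0\tanh r .$$
(In a hyperbolic tube this makes the directions along $\Sigma$ shrink at the
exponential rate $\tau$, as they do at the rate $\tanh R$ in \cite{Ag}.)
We have $y_0\geq1$, with equality near $R$, and
$$a_0'=\tau'+a_0\tanh r-y_0\sech^2r .$$
Hence $(a_0\sech r)'\leq0$, and so $0\leq a_0\leq\tau$. For
$(y,a)=(y_0,a_0)$, both entries of the maximum in \eqref{outer} are at most
$y_0\sech^2r-2a_0\tanh r$. The right side of \eqref{outer} is then at most
$$-(y_0\tanh r+a_0)^2=-\tau^2\leq-\tau(0)^2<-c^2 .$$

Now let $\beta$ be smooth and nonincreasing, with $\beta(u)=2-u$ on $[0,1]$
and $\beta=0$ on $[3,\infty)$. Put
$$a(r)=a_0(r)-\sigma\beta(r/\rho),$$
where we choose first $\sigma>0$ small and then $\rho$ small. Since
$a_0(0)=\tau(0)$, we have $a>c$ on $(0,3\rho]$. For $r\geq3\rho$ we have
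$(y,a)=(y_0,a_0)$. On $[\rho,3\rho]$ we have $y=y_0+O(\rho)$,
$a=a_0+O(\sigma)$ and $a'\geq a_0'$. So \eqref{outer} gives
$\hat K\leq-c^2$ for all $r\geq\rho$.

For $r\leq\rho$ we have $a'\geq\sigma/(2\rho)$ and
$y\leq Y+\int_r^\rho v\,dr$, where $Y=\max y_0$. As $v$ is nonincreasing,
$y\leq(Y+1)v$. Also, with $u=r/\rho$ and $w=\sqrt{1+q^2}$,
$$rvy\leq\rho\,u\,w(u)\Big(Y+\int_u^1w\Big)\leq C\rho,$$
because $\log\log(1/u)/\log(1/u)\to0$ as $u\to0$. For small $\rho$ these
estimates give $a'v\geq C_0y$ and $a/v\geq C_0yr$. The last term in lemma
\ref{curvature} is therefore nonpositive, and $\hat K\leq-a^2<-c^2$.

Since $\int_0^\rho v\,dr=\infty$, the function $\log y$ is proper on
$M\setminus\Sigma$. It satisfies $|d\log y|_{\hat g}=a\leq1$, so $\hat g$ is
complete. Finally, the volume form of $\hat g$ is $y^{-n}v$ times that of
$g$, so
$$\Vol(M\setminus\Sigma,\hat g)\leq\Vol(M,g)+C\int_0^\rho rv\,dr
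=\Vol(M,g)+O(\rho^2).\qedhere$$
\end{proof}

We still owe the proof of lemma \ref{symmetric}. The logarithmic cutoff in
it is the one behind Gromov's local flexibility lemma \cite{G2}, as proved
by B\"ar and Hanke \cite{BH}. We give the argument directly, since we must
keep the other branches totally geodesic.

\begin{proof}[Proof of lemma \ref{symmetric}]
We treat $\Sigma_1,\dots,\Sigma_k$ in turn, losing arbitrarily little in the
curvature bound each time. Suppose that $g$ has curvature
$\leq-\kappa'<0$, that $\Sigma$ is an orthogonal arrangement for $g$, and
that the rotations about $\Sigma_j$ are isometries near $\Sigma_j$ for
$j<i$. Write $r=r_i$, let $\phi_\theta$ be the rotations about $\Sigma_i$,
and let $\bar g$ be the average of the metrics $\phi_\theta^*g$. For small
$\rho$ put
$$g'=g+\chi(r)(\bar g-g),$$
where $0\leq\chi\leq1$ is smooth, $\chi=1$ for $r\leq\rho^2$, $\chi=0$ for
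$r\geq\rho$, and $r|\chi'|+r^2|\chi''|\leq C/|\log\rho|$. A fixed function of
$\log r/\log\rho$ will do.

Since $\Sigma_i$ is totally geodesic, in Fermi coordinates $(z,x)$ we have
$$g=g|_{\Sigma_i}+|dz+\sqrt{-1}\,z\,\omega|^2+O(|z|^2),$$
where $\omega$ is the normal connection form. So all the $\phi_\theta^*g$
have the same 1--jet along $\Sigma_i$, and $\bar g-g$ vanishes there to
second order. For a fixed 1--jet, curvature is an affine function of the
second derivatives of the metric. Hence along $\Sigma_i$ the curvature tensor
of $g_t=g+t(\bar g-g)$, $0\leq t\leq1$, is an average of those of the
$\phi_\theta^*g$, and $g_t$ has curvature $\leq-\kappa'$ there. At any
point, the 2--jet of $g'$ differs from that of $g_t$, with $t=\chi(r)$, by
$O(r|\chi'|+r^2|\chi''|)$. By compactness, $g'$ has curvature at most
$-\kappa'+o(1)$ as $\rho\to0$.

Next we check that $\Sigma$ is an orthogonal arrangement for $g'$. The
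1--jet along $\Sigma_i$ has not changed. For $j\neq i$, let $\nu$ be the
$g$--normal bundle of $\Sigma_j$. By lemma \ref{distance}(1), $\phi_\theta$
preserves $\Sigma_j$ and $dr(\nu)=0$. Along a geodesic of $\Sigma_j$ which
leaves $\Sigma_i$ normally, $\nu$ is spanned by the Jacobi fields with
$J(0)\in\nu\subset T\Sigma_i$ and $J'(0)=0$, because $\Sigma_j$ is totally
geodesic. Under the normal exponential map of $\Sigma_i$, these fields are
the horizontal lifts of $J(0)$ for the normal connection. Rotations preserve
horizontal lifts, so $\phi_\theta$ preserves $\nu$.

A metric $\gamma$ makes $\Sigma_j$ totally geodesic with normal bundle $\nu$
if and only if
$$\gamma(T\Sigma_j,\nu)=0\qquad\text{and}\qquad(L_Z\gamma)|_{T\Sigma_j}=0$$
for every vector field $Z$ with values in $\nu$ along $\Sigma_j$. These
conditions are linear in $\gamma$. They are preserved by $\phi_\theta^*$,
and also by multiplication by $\chi(r)$, since $dr(\nu)=0$. So they hold for
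$g'$. Thus every branch is totally geodesic for $g'$, with the same normal
bundle as before. Orthogonality says that the normal plane of one branch is
tangent to the other, so it persists too.

Finally, for $j<i$ the rotations about $\Sigma_j$ are isometries of $g$ on a
tube about $\Sigma_j$, and they preserve $\Sigma_i$. For small $\rho$, on a
thinner tube about $\Sigma_j$ they therefore preserve $\chi(r)$, and commute
with $\phi_\theta$ on its support. So they preserve $g'$. The maps
$\phi_\theta$ preserve $g'$ on $\{r<\rho^2\}$. An isometry which fixes a
branch pointwise is determined near the branch by its action on the normal
planes. Hence all of these maps are the rotations defined by $g'$, and the
inductive step is complete.
\end{proof}

\section{Applications}

The hypotheses on $\Sigma$ in theorem \ref{cover} are forced if the singular
metric is to be nonpositively curved; compare Charney and Davis \cite{CD}.
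This gives a smoothing theorem with no geometric assumption on the branch
locus.

\begin{corollary}\label{smoothable}
Let $M$ be a closed negatively curved Riemannian manifold, and let
$\Sigma_1,\dots,\Sigma_k$ be closed smoothly embedded submanifolds of
codimension two with normal crossings. Let $N\to M$ be ramified along their
union, with all local degrees at least $2$. If the lifted length metric on
$N$ is locally {\rm CAT(0)}, then $N$ has a smooth Riemannian metric of
negative curvature.
\end{corollary}

\begin{proof}
By theorem \ref{cover} and scaling, it is enough to show that the $\Sigma_i$
form an orthogonal arrangement.

Suppose that the second fundamental form of $\Sigma_i$ is nonzero at some
point, which we may take to lie on no other branch. Arbitrarily near this
point there are minimizing geodesic arcs with endpoints on $\Sigma_i$ and
interior disjoint from $\Sigma_i$. Such an arc has at least two lifts with
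the same endpoints. Both are minimizing, since $N\to M$ does not increase
distances. This contradicts local uniqueness of geodesics.

Now rescale $N$ at a point over $\Sigma_i\cap\Sigma_j$ which lies over no
other branch. The limit is a CAT(0) space. It is the product of $\RR^{n-4}$
with the Euclidean cone on a space $L$, where $L$ is the
$\mathbb{Z}/m_i\times\mathbb{Z}/m_j$ cover of $S^3$ ramified along two
disjoint great circles. By Berestovskii's theorem \cite[II.3.14]{BrH}, $L$ is
CAT(1), so it has no closed local geodesic shorter than $2\pi$.

Let $d$ be the distance between the two circles, and let $\gamma\subset L$ be
a lift of a shortest arc joining them. If $\alpha,\beta$ are the deck
transformations given by the two meridians, then $\gamma$, $\beta\gamma$,
$\alpha\beta\gamma$ and $\alpha\gamma$ form a loop of length $4d$. At each
corner, the two arcs are perpendicular to a singular circle and are
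separated by an angle of at least $2\pi$ on both sides. So the loop is a
local geodesic, and $d\geq\pi/2$. This means that $\Sigma_i$ and $\Sigma_j$
cross orthogonally at the given point, and hence everywhere by continuity.
\end{proof}

Theorem \ref{cover} also has content for locally symmetric spaces. Besides
the pairs $(\RR H^n,\RR H^{n-2})$ and $(\CC H^n,\CC H^{n-1})$ of \cite{GT}
and \cite{Zh}, there is one more totally geodesic pair of codimension two in
rank one, namely $(\CC H^2,\RR H^2)$. Its metric is not invariant under all
the rotations about the submanifold, and the submanifold is not a divisor.

\begin{corollary}
Let $M$ be a closed complex hyperbolic surface, and let $\Sigma\subset M$ be
a closed embedded totally real, totally geodesic surface. Then every cover
of $M$ ramified along $\Sigma$ has a smooth metric of negative curvature.
For every $m\geq2$, so does the orbifold with underlying space $M$ and cone
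angle $2\pi/m$ along $\Sigma$.
\end{corollary}

\begin{proof}
The first statement is a case of theorem \ref{cover}. The proof of that
theorem uses the cover only through the charts $(\zeta,x)$, and the metric
it constructs is invariant under the deck group of each chart. So it also
gives the second statement.
\end{proof}

\noindent{\bf Remark}\quad The proof of theorem \ref{cover} uses the
curvature bound only near $\Sigma$. So if $M$ is nonpositively curved, and
all sectional curvatures at points of the orthogonal arrangement $\Sigma$ are
negative, then $N$ has a smooth metric of nonpositive curvature. By Stadler's
theorem \cite{St}, the hypothesis along $\Sigma$ cannot be dropped. Nor can
one add to theorem \ref{cover} a lower curvature bound depending only on the
dimension and the pinching of $M$, by the examples of Gromov and Thurston
\cite{GT}.

\medskip
We have not treated branches which cross themselves, and theorem \ref{drill}
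does not allow crossings at all. Abresch and Schroeder \cite{AS} drill out
orthogonally crossing submanifolds of hyperbolic manifolds, and it would be
good to know whether this can always be done in variable curvature.

\begin{thebibliography}{99}

\bibitem{AS} U Abresch, V Schroeder, \emph{Graph manifolds, ends of
negatively curved spaces and the hyperbolic 120--cell space},
J. Differential Geom. 35 (1992) 299--336.

\bibitem{Ag} I Agol, \emph{Volume change under drilling}, Geom. Topol. 6
(2002) 905--916.

\bibitem{Al} D Allcock, \emph{Asphericity of moduli spaces via curvature},
J. Differential Geom. 55 (2000) 441--451.

\bibitem{BH} C B\"ar, B Hanke, \emph{Local flexibility for open partial
differential relations}, Comm. Pure Appl. Math. 75 (2022).

\bibitem{Be} I Belegradek, \emph{Complex hyperbolic hyperplane complements},
Math. Ann. 353 (2012) 545--579.

\bibitem{BrH} M Bridson, A Haefliger, \emph{Metric spaces of non-positive
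curvature}, Springer (1999).

\bibitem{CD} R Charney, M Davis, \emph{Singular metrics of nonpositive
curvature on branched covers of Riemannian manifolds}, Amer. J. Math. 115
(1993) 929--1009.

\bibitem{FS} S Fornari, V Schroeder, \emph{Ramified coverings with
nonpositive curvature}, Math. Z. 203 (1990) 123--128.

\bibitem{Fu} K Fujiwara, \emph{A construction of negatively curved
manifolds}, Proc. Japan Acad. Ser. A 64 (1988) 352--355.

\bibitem{G2} M Gromov, \emph{Partial differential relations}, Springer (1986).

\bibitem{G1} M Gromov, \emph{Hyperbolic groups}, in: Essays in group theory,
Springer (1987) 75--263.

\bibitem{GT} M Gromov, W Thurston, \emph{Pinching constants for hyperbolic
manifolds}, Invent. Math. 89 (1987) 1--12.

\bibitem{Ko} S Kojima, \emph{Deformations of hyperbolic 3--cone-manifolds},
J. Differential Geom. 49 (1998) 469--516.

\bibitem{Mi} B Minemyer, \emph{Real hyperbolic hyperplane complements in the
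complex hyperbolic plane}, Adv. Math. 338 (2018).

\bibitem{MS} G\,D Mostow, Y-T Siu, \emph{A compact K\"ahler surface of
negative curvature not covered by the ball}, Ann. of Math. 112 (1980)
321--360.

\bibitem{St} S Stadler, \emph{An obstruction to the smoothability of singular
nonpositively curved metrics on 4--manifolds by patterns of incompressible
tori}, Geom. Funct. Anal. 25 (2015).

\bibitem{ST} M Stover, D Toledo, \emph{Residual finiteness for central
extensions of arithmetic lattices in ${\rm PU}(n,1)$}, Michigan Math. J. 72
(2022).

\bibitem{Wh} H Whitney, \emph{Differentiable even functions}, Duke Math. J.
10 (1943) 159--160.

\bibitem{Zh} F Zheng, \emph{Examples of non-positively curved K\"ahler
manifolds}, Comm. Anal. Geom. 4 (1996) 129--160.

\end{thebibliography}

\end{document}
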